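\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newcommand{\chimax}{\chi_{\max}}
\newcommand{\Mint}{M_{\mathsf{int}}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}

\title{Asymptotically Optimal Matroid-Intersection Coloring\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $k$ matroids on $n$ elements, each of chromatic number at most $\chimax$, we want to
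partition the elements into few common independent sets. For arbitrary instances, the best
published polynomial-time guarantee is $k(k-1)\chimax$ colors. The best published existential
bound is $(2k-1)\chimax$, and its proof is topological.

We give a deterministic algorithm, polynomial in both $n$ and $k$, that uses
$k(\chimax-1)+O(k^{2/3}\chimax)$ colors. The leading term cannot be improved, even for
partition matroids. Thus, as $k$ grows, general matroids can be colored efficiently with the
same number of colors, up to a factor $1+o(1)$, that the greedy algorithm guarantees for
partition matroids. This answers, for large $k$ and in a stronger form, a question of Arndt,
Moseley, Pruhs, Swamy and Zlatin. The result extends to list coloring and to $k$-matchoids.

The proof has two ingredients. The first is a recoloring procedure that generates its own
priorities; by itself it uses $4k\chimax+1$ colors. The second is an \emph{approximate
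partition reduction}, which is available for every matroid although exact partition reductions
are not.
\end{abstract}

\section{Introduction}

Covering a ground set by independent sets is a basic problem in matroid optimization. For one
matroid $M$, Edmonds~\cite{Edm65} determined the least number $\chi(M)$ of sets required. This
paper concerns \emph{$k$-matroid-intersection coloring}. The input consists of loopless matroids
$M_1,\dots,M_k$ on an $n$-element set $U$, given by independence oracles. A \emph{$q$-coloring}
is a partition of $U$ into at most $q$ sets that are independent in every $M_i$, and
$\chi(\Mint)$ is the least $q$ for which one exists. The problem is intractable already for
$k=2$~\cite{BS21}, so guarantees are usually measured against the lower bound
$\chimax=\max_i\chi(M_i)$.

Partition matroids provide the benchmark. There an element conflicts with at most
$k(\chimax-1)$ others, so the greedy algorithm uses at most $k(\chimax-1)+1$ colors. In a
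general matroid, a single element can be spanned by arbitrarily many color classes, and this
argument fails. Two lines of work have tried to recover it.

\begin{itemize}[leftmargin=*]
\item \textbf{Existential bounds.} Aharoni and Berger~\cite{AB06} proved that $2\chimax$ colors
suffice for two matroids, and Berger and Guo~\cite{BG25} refined this to
$\chi(M_1)+\chi(M_2)$. For general $k$ the best published bound is the following.

\begin{theorem}[\cite{ABGK25}]\label{thm:abgk}
For any $k$ matroids, $\chi(\Mint)\le(2k-1)\chimax$.
\end{theorem}

These proofs are topological and do not give efficient algorithms. The authors
of~\cite{ABGK25} conjecture that the bound can be lowered to $k\chimax$, and suggest that even
$(k-1)\chimax+1$ may hold.

\item \textbf{Algorithms.} Several standard classes of matroids can be replaced by partition
matroids at a constant-factor cost in chromatic number~\cite{BSY21,IMP21}. The greedy bound can
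also be attained when all but one of the matroids are partition matroids~\cite{AMPZ25}. However,
general matroids admit no such replacement~\cite{LMP22,AKKO23}. Arndt, Moseley, Pruhs, Swamy and
Zlatin obtained the first guarantee for general matroids that does not depend on $n$.

\begin{theorem}[\cite{AMPSZ26}]\label{thm:ampsz}
For $k\ge2$, a $k(k-1)\chimax$-coloring can be computed in polynomial time.
\end{theorem}

Adamczyk, Arndt, Moseley, Pruhs and Zlatin~\cite{AAMPZ26} later gave a randomized algorithm
using $O(k)\chimax$ colors, provided that $\chimax\ge Ck\log(2nk)$ for a large constant $C$.
\end{itemize}

Question~1 of~\cite{AMPSZ26} asks whether efficient algorithms can come close to
Theorem~\ref{thm:abgk}. We consider a more demanding version.

\begin{question}\label{q}
Can a polynomial-time algorithm color arbitrary matroids with essentially as few colors as the
greedy algorithm guarantees for partition matroids, with no assumption on $\chimax$?
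\end{question}

\subsection{Our Contributions}

We answer Question~\ref{q} affirmatively, up to a term of lower order in $k$.

\begin{theorem}[\textbf{Coloring $k$ matroids}]\label{thm:main}
There are deterministic algorithms, running in time polynomial in $n$ and $k$, that color the
intersection of any $k$ matroids with at most
\begin{enumerate}[(a),itemsep=0.2ex]
\item $4k\chimax+1$ colors;
\item $k(\chimax-1)+97\,k^{2/3}\chimax$ colors;
\item $k(\chimax-1)+24(\chimax+1)\bigl\lceil\sqrt{k\chimax}\,\bigr\rceil$ colors.
\end{enumerate}
The same bounds hold for list coloring and for $k$-matchoids.
\end{theorem}

Part (a) gives an $O(k)$-approximation on all instances and improves
Theorem~\ref{thm:ampsz} for every $k\ge6$. Part (b) is the main result. For large $k$ it
improves the existential bound of Theorem~\ref{thm:abgk} by a factor tending to $2$, and it
establishes both conjectured bounds of~\cite{ABGK25} up to a factor $1+o(1)$ as $k\to\infty$.
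Part (c) is stronger than (b) when $\chimax$ is small. For example, it gives $k+O(\sqrt k)$
colors when $\chimax=2$.

A standard example shows that the leading terms are optimal. Let $p$ be prime and take the
ground set $\mathbb F_p^d\times[m]$, where $d\ge2$. For each of the $k=(p^d-1)/(p-1)$
directions, take the partition matroid whose parts are the sets $\ell\times[m]$, for lines $\ell$
in that direction. Then $\chimax=pm$. Any two elements share a part, so $\chi(\Mint)=p^dm$.
For $d=2$ this equals $(k-1)\chimax$, and for $m=1$ it equals $k(\chimax-1)+1$. Adding free
matroids and using the prime number theorem, we see that for every large $k$ some instance needs
$(1-o(1))k\chimax$ colors.

Parts (b) and (c) rest on a structural statement about a single matroid. It says that, after a
small increase in the size of the parallel classes, a sparse random set spans little more than
the parallel classes of its own elements.

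\begin{theorem}[\textbf{Approximate partition reduction}]\label{thm:reduction}
Let $M$ be a loopless matroid on $E$, let $\Delta=\chi(M)$, and let $\eps\in(0,1]$. There is a
loopless matroid $N$ on $E$ with the following properties.
\begin{enumerate}[(a),itemsep=0.2ex]
\item Every independent set of $N$ is independent in $M$.
\item Every parallel class of $N$ has fewer than $(1+\eps)\Delta$ elements.
\item Let $S\subseteq E$, and let $R$ contain each element of $S$ independently with probability
$p$. The expected number of elements of $\spn_N(R)$ whose parallel class misses $R$ is at most
$16(p\Delta)^2|S|/\eps$.
\end{enumerate}
\end{theorem}

For a partition matroid the quantity in (c) is zero. For $M$ itself, the immediate bound is
$p\Delta|S|$, which is of first order in $p\Delta$.

Our results have two limitations. First, they do not improve Theorem~\ref{thm:ampsz} for
$k\le5$, and they say nothing new about two matroids or Rota's basis conjecture. Second, we have
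not optimized constants: as stated, Theorem~\ref{thm:main}(b) overtakes Theorem~\ref{thm:abgk}
for all values of $\chimax$ only when $k$ is about $10^6$.

\section{Technical Overview}

Write $\Delta=\chimax$. A set $I$ spans at most $\Delta|I|$ elements in each matroid. Hence, in
any partial coloring, the \emph{average} element is blocked in at most $k\Delta$ colors. The
difficulty is that particular elements can be blocked in all of them.

\subsection{Coloring with Evictions: Theorem~\ref{thm:main}(a) (see Section~\ref{sec:basic})}

Every element carries a weight, initially $1$. An uncolored element may enter a color class by
evicting elements of at most half its own weight in total. If it cannot afford any color, it
raises its weight until it can. Evicted elements return to the uncolored pool.

To prove termination, we charge every increase in weight to the insertions that caused it,
including insertions that have since been evicted. The averaging bound above applies to this
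entire history. It gives a linear inequality that bounds the total weight of all insertions by
a polynomial.

The eviction rule is that of streaming and preemptive online algorithms for weighted matching
and matroid intersection~\cite{FKMSZ05,Bad11}. In those algorithms the weights are part of the
input and evicted elements are lost. Here the algorithm creates the weights, and every element
must eventually be placed.

\subsection{Removing the Factor 4: Theorem~\ref{thm:main}(b,c) (see
Sections~\ref{sec:reduction} and~\ref{sec:main})}

Conflicts between parallel elements need no evictions, since we can avoid them greedily at a
cost of about $k\Delta$ colors. With that many colors, an average color class has about a $1/k$
fraction of the elements it could hold in any one matroid. One might therefore expect longer
circuits to matter only to second order.

This is false in general. Take the graphic matroid of many triangles sharing one edge $h$. Once
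a color class spans $h$, the other two edges of each triangle behave as a parallel pair. The
remedy is to contract $h$ in advance, so that these pairs really are parallel.

We measure such hidden parallelism by a quantity called \emph{pressure}, defined from a
submodular function. Whenever a small set exerts a large total pressure, we contract it. Each
element can absorb only a bounded amount of pressure, so the contracted part stays small, and we
treat it recursively. The final algorithm adds pressure to the price of a color. It need not
search for high-pressure sets: it tests only the sets arising in its own history, and restarts
when a test fails.

Refining a matroid along a chain of flats is also used in~\cite{LOSZ20,AMPSZ26}, where the chain
comes from tight LP constraints. Our way of growing the chain is closer to the construction of
online contention resolution schemes in~\cite{FSZ16}. Conditioning until further conditioning
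has little effect is the idea behind correlation rounding~\cite{BRS11,RT12}.

\section{Preliminaries and notation}

We work in the following generality. A \emph{$k$-matchoid} on $U$ is a family of loopless
matroids $M_i$ on sets $U_i\subseteq U$, such that $J(e)=\{i:e\in U_i\}$ has at most $k$ members
for every $e\in U$. A set $I$ is \emph{common independent} if $I\cap U_i$ is independent in $M_i$
for every $i$. The intersection of $k$ matroids is the case in which $U_i=U$ for all $i$.

In \emph{list coloring}, each element $e$ has a list $L(e)$ of $q$ colors and must receive one
of them, so that every color class is common independent. Ordinary coloring is the case
$L(e)=[q]=\{1,\dots,q\}$. Throughout, $n=|U|$ and $\Delta=\max_i\chi(M_i)\le n$. We write $A+e$
for $A\cup\{e\}$, and $w(A)$ for $\sum_{e\in A}w(e)$.

\subsubsection*{Matroid preliminaries}

For a matroid $M$ with rank function $r$, let $\spn_M(A)=\{e:r(A+e)=r(A)\}$. A \emph{flat} is a
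set equal to its span. In a loopless matroid, the \emph{parallel class} of $e$ is
$\spn_M(\{e\})$, which includes $e$. Restriction and contraction are written $M|F$ and $M/F$.

\begin{fact}[\cite{Edm65}]\label{fact:edmonds}
A matroid $M$ satisfies $\chi(M)\le\Delta$ if and only if $|X|\le\Delta\,r(X)$ for all $X$. In
that case $|\spn_M(A)|\le\Delta|A|$ for all $A$. The number $\chi(M)$ can be computed in
polynomial time.
\end{fact}

\begin{fact}[see~\cite{Sch03}]\label{fact:sfm}
The minimizers of a submodular function over the supersets of a given set are closed under
union. The minimum value and the largest minimizer can be computed in polynomial time from a
value oracle.
\end{fact}

\section{Coloring with Evictions: Proof of Theorem~\ref{thm:main}(a)}\label{sec:basic}

We first set up the insertion step, which both algorithms use. It applies to any $k$-matchoid.
We write $\spn_i(A)$ for the span of $A\cap U_i$ in its $i$th matroid.

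We maintain disjoint common independent sets $I_c$, one for each color, and positive integer
weights $w(e)$. For an integer $t\ge1$, let $I_c^t=\{f\in I_c:w(f)\ge t\}$. The \emph{price} of
color $c$ for an uncolored element $e$ is
\[
p(e,c)=\bigl|\{(i,t):\ i\in J(e),\ t\ge1,\ e\in\spn_i(I_c^t)\}\bigr|.
\]

The operation $\textsc{Insert}(e,c)$ works as follows. For each $i\in J(e)$ with
$e\in\spn_i(I_c)$, consider the unique circuit of the $i$th matroid in $(I_c\cap U_i)+e$. Let
$f_i$ be a lightest element of this circuit other than $e$. Uncolor, or \emph{evict}, all the
elements $f_i$, and add $e$ to $I_c$.

The new class is common independent. Moreover, $e\in\spn_i(I_c^t)$ holds exactly when
$t\le w(f_i)$. Hence the evicted elements have total weight at most $p(e,c)$.

Each call is an \emph{insertion}, and its \emph{weight} is the value of $w(e)$ at the time of
the call. An insertion is \emph{live} until its element is next evicted. Let $W$ be the total
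weight of all insertions so far. Let $H_c^t$ be the set of elements that have ever been inserted
into color $c$ with weight at least $t$. An insertion of weight $w$ is recorded for $w$ values
of $t$ and lies in at most $k$ of the sets $U_i$, so
\begin{equation}\label{eq:history}
\sum_{i,c,t}|H_c^t\cap U_i|\le kW.
\end{equation}
In both algorithms an element's weight changes only while it is uncolored. Consequently
$I_c^t\subseteq H_c^t$ at all times.

\begin{lemma}\label{lem:ledger}
If every call $\textsc{Insert}(e,c)$ is made with $w(e)\ge2p(e,c)$, then $W\le2w(U)$ after every
insertion.
\end{lemma}

\begin{proof}
The live insertions have distinct elements, so their total weight is at most $w(U)$. Each
insertion evicts at most half its own weight, so the other insertions have total weight at most
$W/2$. Thus $W\le w(U)+W/2$.
\end{proof}

\begin{algorithm}[ht]
\caption{Coloring with evictions}\label{alg:basic}
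\begin{algorithmic}[1]
\State Set $I_c\gets\emptyset$ for all $c$, and $w(e)\gets1$ for all $e$.
\While{some element $e$ is uncolored}
\State Choose $c\in L(e)$ minimizing $p(e,c)$.
\State Set $w(e)\gets\max\{w(e),\,2p(e,c)\}$ and call $\textsc{Insert}(e,c)$.
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Run Algorithm~\ref{alg:basic} on the matroids $M_i$, with lists of size $q=4k\Delta+1$. Consider
the moment after any insertion. The weight of $e$ is either $1$ or twice the smallest of $q$
prices seen at some earlier time. The sets $H_c^t$ only grow, so
\[
w(e)\le1+\frac2q\,\bigl|\{(i,c,t):e\in\spn_i(H_c^t)\}\bigr|.
\]
Summing over $e$ and using Fact~\ref{fact:edmonds} and~\eqref{eq:history}, we get
$w(U)\le n+2k\Delta W/q$. Lemma~\ref{lem:ledger} now gives
\begin{equation}\label{eq:basic}
W\le2n+\frac{4k\Delta}{q}\,W,
\end{equation}
that is, $W\le2nq$. Every insertion has weight at least $1$. So there are at most $2nq$
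iterations, and all weights are at most $2nq$. The algorithm stops only when every element is
colored.
\end{proof}

\section{Approximate Partition Reduction: Proof of
Theorem~\ref{thm:reduction}}\label{sec:reduction}

In this section $M$ is a single loopless matroid on $E$, with rank function $r$ and
$\chi(M)\le\Delta$. Fix an integer $b\in[\Delta]$ and put
\[
D=\Delta+b,\qquad K=\frac{2D\Delta}{b}.
\]

\subsection{Closed Sets and Refinements}

Let $g(X)=Dr(X)-|X|$. This function is submodular, and $g(X)\ge b\,r(X)$ by
Fact~\ref{fact:edmonds}. Call $F$ \emph{closed} if $g(X)>g(F)$ for every $X\supsetneq F$.
Equivalently,
\begin{equation}\label{eq:closed}
|X\setminus F|<D\bigl(r(X)-r(F)\bigr)\qquad\text{for all }X\supsetneq F.
\end{equation}
Closed sets are flats, and both $\emptyset$ and $E$ are closed. Let $\cl(S)$ be the largest
minimizer of $g$ over the supersets of $S$. By maximality, $\cl(S)$ is closed.

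\begin{claim}\label{cl:closure}
If $S\subseteq F$ and $F$ is closed, then $\cl(S)\subseteq F$. In particular, $\cl$ is monotone
and $\cl(\emptyset)=\emptyset$. Moreover, $|\cl(S)|\le K|S|/2$ for every $S$.
\end{claim}

\begin{proof}
Let $X=\cl(S)$. Since $S\subseteq X\cap F$, we have $g(X\cap F)\ge g(X)$. Submodularity gives
$g(X\cup F)\le g(F)$, so $X\subseteq F$. For the last assertion,
$b\,r(X)\le g(X)\le g(S)\le D|S|$, and hence $|X|\le\Delta r(X)\le D\Delta|S|/b$.
\end{proof}

A \emph{chain} is a sequence of closed sets $E=F_0\supseteq F_1\supseteq\cdots$ that is
eventually empty. Its \emph{layers} are the sets $E_\ell=F_\ell\setminus F_{\ell+1}$, and its
\emph{refinement} is the matroid
\[
N=\bigoplus_{\ell\ge0}\,(M|F_\ell)/F_{\ell+1}.
\]
Every independent set of $N$ is independent in $M$. Since the $F_\ell$ are flats, $N$ is loopless
and, for every $G\subseteq E$,
\begin{equation}\label{eq:span}
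\spn_N(G)\cap E_\ell=\spn_M\bigl(F_{\ell+1}\cup(G\cap E_\ell)\bigr)\setminus F_{\ell+1}.
\end{equation}
Let $s(e)$ be the size of the parallel class of $e$ in $N$. By~\eqref{eq:closed}
and~\eqref{eq:span},
\begin{equation}\label{eq:class}
s(e)\le D-1.
\end{equation}

\subsection{Pressure}

For $A\subseteq E$ and $e\in E$, define
\[
\varphi(A)=\min_{A\subseteq X\subseteq E}\Bigl(r(X)-\frac{|X|}{2D}\Bigr),\qquad
\varphi(e\mid A)=\varphi(A+e)-\varphi(A).
\]
The function $\varphi$ depends only on $M$, not on the chain. It can be evaluated in polynomial
time by Fact~\ref{fact:sfm}.

\begin{claim}\label{cl:phi}
The marginal $\varphi(e\mid A)$ lies in $[0,1]$, is nonincreasing in $A$, and is zero if
$e\in\spn_M(A)$. For a chain and $e\in E_\ell$,
\[
\varphi(F_{\ell+1})=r(F_{\ell+1})-\frac{|F_{\ell+1}|}{2D},\qquad
\varphi(e\mid F_{\ell+1})=1-\frac{s(e)}{2D}>\frac12 .
\]
\end{claim}

\begin{proof}
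Clearly $\varphi$ is monotone. Taking the union and intersection of minimizers shows that it is
submodular, so its marginals are nonincreasing. If $X$ attains $\varphi(A)$, then $X+e$ is a
candidate for $\varphi(A+e)$. This shows that the marginal is at most $1$, and that it is $0$
when $e\in\spn_M(A)$.

Let $F=F_{\ell+1}$. For $X\supseteq F$ put $\rho=r(X)-r(F)$. The objective at $X$ exceeds the
objective at $F$ by $\rho-|X\setminus F|/(2D)$, which is at least $\rho/2$
by~\eqref{eq:closed}. This proves the formula for $\varphi(F)$. Now suppose also that $e\in X$,
so that $\rho\ge1$. If $\rho\ge2$, the excess is at least $1$. If $\rho=1$, the smallest excess
is $1-s(e)/(2D)$, attained at $X=\spn_M(F+e)$. It is greater than $1/2$ by~\eqref{eq:class}.
\end{proof}

\begin{definition}[\textbf{Pressure}]
Given a chain, the \emph{pressure} of a set $G\subseteq E$ on an element $e\in E_\ell$ is
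\[
\lambda(e,G)=\varphi(e\mid F_{\ell+1})-\varphi\bigl(e\mid F_{\ell+1}\cup(G\cap E_\ell)\bigr).
\]
We call $G$ a \emph{witness} if $\sum_{e\in E}\lambda(e,G)>K|G|$.
\end{definition}

By Claim~\ref{cl:phi}, $\lambda(e,G)$ is nonnegative and nondecreasing in $G$, and
$\lambda(e,\emptyset)=0$. The next lemma shows that pressure accounts for everything a set spans
outside its own parallel classes.

\begin{lemma}\label{lem:span}
Let $g_1,\dots,g_m$ be a sequence of elements of $E$, possibly with repetitions. Put
$G_j=\{g_1,\dots,g_j\}$ and $\lambda_j=\lambda(g_j,G_{j-1})$. Call the index $j$
\emph{redundant} if $g_j\in\spn_N(G_{j-1})$, and \emph{new} otherwise.
\begin{enumerate}[(a),itemsep=0.2ex]
\item Every redundant $j$ has $\lambda_j\ge1/2$.
\item At most $2D\sum_{j\text{ new}}\lambda_j$ elements of $\spn_N(G_m)$ lie outside the
parallel classes of the elements $g_j$ with $j$ new.
\end{enumerate}
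\end{lemma}

\begin{proof}
For redundant $j$, the second term in the definition of $\lambda_j$ vanishes by~\eqref{eq:span}
and Claim~\ref{cl:phi}. The first term exceeds $1/2$. This proves (a).

For (b) we treat each layer separately, so assume that all $g_j$ lie in $E_\ell$. Put
$F=F_{\ell+1}$ and $X=\spn_M(F\cup G_m)$. The number of new indices is $\rho=r(X)-r(F)$.
Redundant indices have zero marginal, so telescoping gives
\[
\sum_{j\text{ new}}\Bigl(1-\frac{s(g_j)}{2D}-\lambda_j\Bigr)
=\varphi(F\cup G_m)-\varphi(F)\le\rho-\frac{|X\setminus F|}{2D}.
\]
The inequality uses $X$ as a candidate for $\varphi(F\cup G_m)$. Rearranging,
\[
|\spn_N(G_m)|=|X\setminus F|\le\sum_{j\text{ new}}s(g_j)+2D\sum_{j\text{ new}}\lambda_j .
\]
The parallel classes of the new elements are disjoint subsets of $\spn_N(G_m)$, so (b) follows.
\end{proof}

\subsection{Eliminating Witnesses}

We maintain sets $S_0,S_1,\dots$, initially empty, and put $F_0=E$ and $F_{\ell+1}=\cl(S_\ell)$.
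Given a witness $G$, the operation $\textsc{Refine}(G)$ chooses a layer $\ell$ with
\begin{equation}\label{eq:layerwitness}
\sum_{e\in E_\ell}\lambda(e,G)>K|G\cap E_\ell|
\end{equation}
and adds $G\cap E_\ell$ to $S_\ell$. Such a layer exists because the layers partition $E$. The
operation takes polynomial time.

\begin{lemma}\label{lem:refine}
Under any sequence of \textsc{Refine} operations, the sets $F_\ell$ form a chain and satisfy
$|F_{\ell+1}|\le|F_\ell|/2$. There can be at most $|E|$ operations.
\end{lemma}

\begin{proof}
The sets $S_\ell$ only grow, and hence so do the sets $F_\ell$. Elements are added to $S_\ell$
only from $F_\ell$, so $S_\ell\subseteq F_\ell$. Claim~\ref{cl:closure} then gives
$F_{\ell+1}\subseteq F_\ell$.

Fix $\ell$. For each $e\in E$, the quantity $\varphi(e\mid F_{\ell+1})$ never increases and stays
in $[0,1]$. After an operation on layer $\ell$, the new $F_{\ell+1}$ contains both the old one
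and $G\cap E_\ell$. By~\eqref{eq:layerwitness}, these quantities therefore drop by more than
$K|G\cap E_\ell|$ in total over the elements that belong to $F_\ell$ at that time. Those elements
remain in $F_\ell$, and each can drop by at most $1$ altogether. Summing over all operations on
layer $\ell$ gives $K|S_\ell|\le|F_\ell|$. By Claim~\ref{cl:closure},
\[
|F_{\ell+1}|\le K|S_\ell|/2\le|F_\ell|/2 .
\]
In particular, the chain is eventually empty and $\sum_{\ell\ge1}|F_\ell|\le|E|$.

Finally, \eqref{eq:layerwitness} forces $G\cap E_\ell\neq\emptyset$, since otherwise both sides
vanish. So every operation strictly enlarges some $F_{\ell+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take $b=\lceil\eps\Delta\rceil$. Apply \textsc{Refine} until no witness remains, and let $N$ be
the resulting refinement. Property (a) holds for every refinement, and (b) follows
from~\eqref{eq:class}.

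For (c), fix an order on $S$, and let $R_{<e}$ be the part of $R$ that precedes $e$. By
Lemma~\ref{lem:span}(b), the expectation in question is at most
\[
2D\sum_{e\in S}p\,\E\,\lambda(e,R_{<e})
\le2Dp\,\E\sum_{e\in E}\lambda(e,R)\le2DKp^2|S|.
\]
Since $D\le2\Delta$, we have $2DK=4D^2\Delta/b\le16\Delta^2/\eps$.
\end{proof}

\section{Asymptotically Optimal Coloring: Proof of Theorem~\ref{thm:main}(b,c)}\label{sec:main}

We prove the following parametrized statement.

\begin{theorem}\label{thm:technical}
Let $b\in[\Delta]$, $D=\Delta+b$ and $\eta=\bigl\lceil\sqrt{k\Delta/b}\,\bigr\rceil$. Given a
$k$-matchoid and lists of size $q=k(D-2)+24D\eta$, a list coloring can be computed
deterministically in time polynomial in $n$ and $k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b,c)]
Part (c) is the case $b=1$. For (b), take $b=\lceil\Delta k^{-1/3}\rceil$. Then
$k(b-1)\le k^{2/3}\Delta$, $D\le2\Delta$, and $\eta\le\lceil k^{2/3}\rceil\le2k^{2/3}$. Hence
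\[
q=k(\Delta-1)+k(b-1)+24D\eta\le k(\Delta-1)+97k^{2/3}\Delta.\qedhere
\]
\end{proof}

\subsection{Algorithm}

For each matroid $M_i$ we maintain a chain as in Section~\ref{sec:reduction}, with refinement
$N_i$ and pressure function $\lambda^{(i)}$. From now on, spans, prices and insertions all refer
to the matroids $N_i$. A coloring for the $N_i$ is also a coloring for the $M_i$.

A color $c\in L(e)$ is \emph{available} for an uncolored element $e$ if, for every $i\in J(e)$,
the parallel class of $e$ in $N_i$ is disjoint from $I_c$. By~\eqref{eq:class}, at most $k(D-2)$
colors are unavailable. So at least $24D\eta$ colors are always available.

Besides its price, each color has a \emph{toll}
\[
y(e,c)=\sum_{i\in J(e)}\ \sum_{t\ge1}\lambda^{(i)}\bigl(e,\,H_c^t\cap U_i\bigr).
\]
The sum is finite, because $H_c^t$ is empty once $t$ exceeds all weights.

\begin{algorithm}[ht]
\caption{Coloring with evictions and refinement}\label{alg:main}
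\begin{algorithmic}[1]
\State Give every $M_i$ the trivial chain, so that $N_i=M_i$.
\State Set $I_c\gets\emptyset$ and $w(e)\gets1$ for all $c$ and $e$, and erase the history of
insertions.\label{step:restart}
\While{some element $e$ is uncolored}
\State Choose an available color $c$ minimizing $z(e,c)=2p(e,c)+y(e,c)/\eta$.\label{step:choose}
\State Set $w(e)\gets\max\{w(e),\lceil z(e,c)\rceil\}$ and call $\textsc{Insert}(e,c)$.
\If{$H_c^t\cap U_i$ is a witness for the chain of $M_i$, for some $i$ and $t$}\label{step:test}
\State Apply \textsc{Refine} to one such witness and go to line~\ref{step:restart}.
\EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

A \emph{run} is the period between two executions of line~\ref{step:restart}, or from the last
execution onward. The chains are fixed during a run, and $W$ and $H_c^t$ refer to the current
run.

\subsection{Analysis (Proof of Theorem~\ref{thm:technical})}

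The key claim is that every run is short.

\begin{lemma}\label{lem:run}
After every insertion of a run, $W\le4n$.
\end{lemma}

We first show how this implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
By Lemma~\ref{lem:refine}, there are at most $\sum_i|U_i|\le kn$ restarts. By
Lemma~\ref{lem:run}, each run has at most $4n$ iterations and all weights are at most $4n$.
Hence only values $t\le4n$ matter in prices, tolls and tests. Pressures are multiples of
$1/(2D)$ and are computed by submodular function minimization, so each iteration takes
polynomial time. The last run ends with every element colored.
\end{proof}

It remains to prove Lemma~\ref{lem:run}. Fix a run and a moment just after one of its
insertions. Let $Z(i,c,t)$ be the set of elements $e\in U_i$ such that, at some execution of
line~\ref{step:choose} for $e$ so far, the color $c$ was available and $e\in\spn_i(I_c^t)$.
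These sets record all the prices that the algorithm has seen. The next lemma bounds them by the
tolls that it has paid. It replaces the bound of order $k\Delta W$ in Section~\ref{sec:basic} by
one of order $\eta\Delta W$.

\begin{lemma}\label{lem:prices}
$\displaystyle\sum_{i,c,t}|Z(i,c,t)|\le2D\eta\,W$.
\end{lemma}

\begin{proof}
Fix $i,c,t$. List in time order the insertions into color $c$ that have weight at least $t$ and
whose element lies in $U_i$. Let $g_1,\dots,g_m$ be their elements, and define $\lambda_j$ and
the new and redundant indices as in Lemma~\ref{lem:span}, applied to $N_i$. We claim that
\begin{equation}\label{eq:Z}
|Z(i,c,t)|\le2D\sum_{j=1}^m\lambda_j .
\end{equation}
For each parallel class $P$ of $N_i$ that meets $Z(i,c,t)$, fix an execution $\tau_P$ of
line~\ref{step:choose} that put an element of $P$ into $Z(i,c,t)$. At that time,
\[
P\subseteq\spn_i(I_c^t)\qquad\text{and}\qquad P\cap I_c=\emptyset .
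\]
We divide these classes into two types.

\emph{Type 1: none of the listed insertions made before $\tau_P$ has its element in $P$.} At time
$\tau_P$, the class $P$ is already spanned by elements of earlier listed insertions. So every $j$
with $g_j\in P$ is redundant. Thus $P$ lies in $\spn_i(\{g_1,\dots,g_m\})$ and contains no $g_j$
with $j$ new. By Lemma~\ref{lem:span}(b), the classes of type~1 have at most
$2D\sum_{j\text{ new}}\lambda_j$ elements in total.

\emph{Type 2: some listed insertion made before $\tau_P$ has its element in $P$.} Order these
classes as $P_1,\dots,P_a$ by increasing $\tau_P$, and let $j_u$ be the index of such an
insertion for $P_u$. The indices $j_u$ are distinct. Since $P_u\cap I_c=\emptyset$ at time
$\tau_{P_u}$, insertion $j_u$ is no longer live at that time. An insertion never becomes live
again, so none of $j_1,\dots,j_u$ is live at time $\tau_{P_u}$. The set $I_c^t\cap U_i$ consists
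of the elements of the live listed insertions, and it spans $g_{j_u}$ at that time. Therefore
\[
g_{j_u}\in\spn_i\bigl(\{g_j: j\notin\{j_1,\dots,j_u\}\}\bigr)\qquad\text{for }u=1,\dots,a.
\]
Deleting the terms $j_1,\dots,j_a$ from the sequence, one at a time, thus never lowers its rank.
It follows that $a$ is at most $m$ minus that rank, which is the number of redundant indices.
By~\eqref{eq:class} and Lemma~\ref{lem:span}(a), the classes of type~2 have at most
$Da\le2D\sum_{j\text{ redundant}}\lambda_j$ elements in total. This proves~\eqref{eq:Z}.

Now sum~\eqref{eq:Z} over $i,c,t$. An insertion of $e$ into $c$ with weight $w$ contributes
\[
2D\sum_{i\in J(e)}\ \sum_{t\le w}\lambda^{(i)}(e,H_c^t\cap U_i)\le2D\,y(e,c)\le2D\eta\,w,
\]
where $H_c^t$ and $y(e,c)$ are evaluated just before that insertion. The last inequality holds
because $w\ge z(e,c)\ge y(e,c)/\eta$. Summing over all insertions proves the lemma.
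\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:run}]
Let $\bar y(e,c)$ be the toll computed from the history just before the latest insertion. Tolls
only increase during a run, so $\bar y(e,c)$ bounds every value of $y(e,c)$ that has been used.
Just before the latest insertion, each set $H_c^t\cap U_i$ was either empty or had passed the
test in line~\ref{step:test}. None of them was a witness, so~\eqref{eq:history} gives
\begin{equation}\label{eq:tolls}
\sum_{e,c}\bar y(e,c)\le K\sum_{i,c,t}|H_c^t\cap U_i|\le KkW\le2D\eta^2\,W .
\end{equation}
The last step uses $K=2D\Delta/b$ and $\eta^2\ge k\Delta/b$.

The weight of an element $e$ is either $1$ or equal to $\lceil z(e,c)\rceil$ for a color $c$
chosen in line~\ref{step:choose}. That color minimized $z(e,\cdot)$ over at least $24D\eta$
available colors. Bounding the minimum by the average,
\[
w(e)\le1+\frac1{24D\eta}
\Bigl(2\,\bigl|\{(i,c,t):e\in Z(i,c,t)\}\bigr|+\frac1\eta\sum_c\bar y(e,c)\Bigr).
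\]
Sum over $e$ and apply Lemma~\ref{lem:prices} and~\eqref{eq:tolls}. This gives
\[
w(U)\le n+\frac{4D\eta W+2D\eta W}{24D\eta}=n+\frac W4 .
\]
Every insertion is made with $w(e)\ge2p(e,c)$, so Lemma~\ref{lem:ledger} applies. Hence
$W\le2n+W/2$, that is, $W\le4n$.
\end{proof}

\begin{remarks}\
\begin{enumerate}[label=\arabic*.,leftmargin=*]
\item Algorithm~\ref{alg:basic} may process the uncolored elements in any order, and its analysis
involves only the elements processed so far. With $q=8k\Delta$, inequality~\eqref{eq:basic} gives
$W\le4n$. So if elements arrive online and $\Delta$ is known, an $8k\Delta$-coloring can be
maintained with at most four insertions per arrival, amortized.

\item Since $\chimax$ is at most the ceiling of the optimum of the natural covering LP,
Theorem~\ref{thm:main}(b) rounds that LP in polynomial time to within a factor $k+O(k^{2/3})$ of
this ceiling. The corresponding factor in~\cite{AMPSZ26} is $k(k-1)$.

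\item The term $k^{2/3}$ balances the cost $k(b-1)$ of enlarging the parallel classes against the
$24D\eta$ spare colors. We do not know whether it can be removed, that is, whether a
$(k(\chimax-1)+1)$-coloring of arbitrary matroids can be found in polynomial time.
\end{enumerate}
\end{remarks}

\end{document}
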